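\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\title{Harmonic map heat flows with any compact set of singular times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
For every $m\ge3$ and every compact set $E\subset(0,\infty)$, we construct a smooth map from a closed $m$-manifold to a closed manifold whose harmonic map heat flow is singular exactly at the times in $E$. More generally, the spacetime singular set can be any compact subset of $\Sigma\times(0,\infty)$, where $\Sigma$ is a given submanifold of codimension three in $\Sp^3\times\Sigma$. The flow is the only equivariant weak solution with its initial data, so it is the Chen--Struwe solution for every equivariant embedding of the target. It is also a strong limit of smooth global flows and loses no energy at its singularities.
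\end{abstract}
\subjclass[2020]{58E20, 58J35, 35B44}
\keywords{Harmonic map heat flow, singular times, prescribed singular sets}
\maketitle

\section{Introduction}\label{sec:introduction}

Let $M$ be a closed Riemannian manifold of dimension $m$, and let $N\subset\R^L$ be a closed submanifold with second fundamental form $\mathrm{II}$. A family of maps $u(\cdot,t):M\to N$ is a harmonic map heat flow if
\begin{equation}\label{eq:flow}
 \partial_tu=\Delta u-\mathrm{II}(u)(\nabla u,\nabla u).
\end{equation}
Eells--Sampson \cite{ES} introduced this flow and showed that it stays smooth when $N$ has nonpositive curvature. For $m=2$ and any target, Struwe \cite{Str85} constructed a global solution with finitely many singular points in spacetime. There are only finitely many because each one uses up a definite amount of energy. Chang--Ding--Ye \cite{CDY} showed that such points occur. On planar domains, D\'avila--del Pino--Wei \cite{DPW} prescribed any finite set of blow-up points at the first singular time.

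For $m\ge3$, finite-time blow-up was proved by Coron--Ghidaglia \cite{CG} and Chen--Ding \cite{CD}. Using the monotonicity formula of \cite{Str88}, Chen--Struwe \cite{CS} constructed global weak solutions by penalization. Their solutions are smooth outside a closed set of locally finite $m$-dimensional parabolic Hausdorff measure. Cheng \cite{Che} showed that each time slice of this set has finite $(m-2)$-dimensional measure. Its stratification and rectifiability were studied by Lin--Wang \cite{LW}, Cheeger--Haslhofer--Naber \cite{CHN}, and Fu--Wang--Wu--Zhang \cite{FWWZ}.

These results leave open how often a flow from smooth data can become singular and recover. For corotational maps between round spheres, the numerical and asymptotic study of Biernat--Bizo\'n \cite{BB} describes a finite sequence of blow-ups, each followed by immediate recovery. One may ask whether the singular times always form a finite set, or at least a set with finitely many components. Weak solutions are not unique in general \cite{Cor,BDV,Top02}. A convincing counterexample should therefore be determined by its initial data, and not by choices made at the singular times.

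For other geometric problems, very irregular singular sets have been constructed by choosing a smooth metric. Simon \cite{Sim} did this for stable minimal hypersurfaces, and Tsiamis \cite{Tsi} for mean curvature flow at its first singular time. The closest work to ours is that of Jiang--Li--Yu \cite{JLY}. They realized every compact null subset of a circle in the three-torus as the singular set of a stationary harmonic map, by passing to a graph and perturbing the metric of the target. Regarded as flows, their maps are singular at all times, including the initial one.

We prescribe the whole spacetime singular set of a flow with smooth initial data. By a \emph{weak solution} with initial data $u_0$ we mean a map that lies in $H^1(M\times(0,T);N)$ for every $T$, satisfies \eqref{eq:flow} in distributions, and has trace $u_0$ at $t=0$. No energy inequality is required. Its singular set $\sing u$ is the complement of the largest open subset of $M\times(0,\infty)$ on which it is smooth. Fix a point $o$ of the round sphere $\Sp^3$, and let $SO(3)$ act on $\Sp^3$ by rotations about $o$.

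\begin{theorem}\label{thm:main}
Let $m\ge3$, let $\Sigma$ be a closed connected Riemannian manifold of dimension $m-3$, and set $M=\Sp^3\times\Sigma$. For every compact set $K\subset\Sigma\times(0,\infty)$ there are a smooth closed Riemannian manifold $N$ with an isometric $SO(3)$-action and a smooth equivariant map $u_0:M\to N$ with the following properties.
\begin{enumerate}
\item There is exactly one equivariant weak solution $u$ with initial data $u_0$, and
\[
 \sing u=\{o\}\times K.
\]
\item For every equivariant isometric embedding of $N$, the Chen--Struwe approximations with initial data $u_0$ converge to $u$.
\item There are smooth solutions $u^s:M\times[0,\infty)\to N$, $0<s\le1$, such that $u^s(\cdot,0)\to u_0$ in $C^\infty$ and $u^s\to u$ in $H^1(M\times(0,T))$ for every $T$, as $s\downarrow0$. For every $t>0$,
\[
 \frac12\int_M|\nabla u(\cdot,t)|^2+\int_0^t\!\!\int_M|\partial_tu|^2=\frac12\int_M|\nabla u_0|^2.
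\]
\end{enumerate}
\end{theorem}

Taking $K=\{y_0\}\times E$, we see that in every dimension $m\ge3$, every compact set $E\subset(0,\infty)$ is the set of singular times of such a flow, with one singular point at each of these times. Thus singular times can accumulate from either side or form a Cantor set of positive measure, and both questions above have a negative answer. Other choices of $K$ give singular sets of any parabolic Hausdorff dimension in $[0,m-1]$. We know of no earlier Chen--Struwe solution from smooth data whose set of singular times has infinitely many components.

By (3), $u$ is also a suitable solution in the sense of \cite{Fel,FWWZ}. Our target depends on $K$, and its metric is only smooth. We make no claim about real analytic targets, or about uniqueness among solutions that break the symmetry.

\subsection{Proof ideas}

The target is $P\times\Sp^3$, where $P$ has negative curvature and the sphere is elongated so that its equator map is strictly stable. Near $\{o\}\times\Sigma$, the spherical component of $u$ is close to a smooth harmonic map concentrated at a scale $a(y,t)$. This is the kind of profile seen in Type~II blow-up for round spheres of high dimension \cite{BS,GIN}. We choose $a$ in advance, vanishing to infinite order on $K$, much as in \cite{Sim}. A formal expansion then gives an approximate solution whose error is small and vanishes to infinite order on the axis of symmetry.

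We remove the error by changing the target. For the strategy of choosing the solution first and the nonlinearity afterwards, see Tao \cite{Tao} and \cite{JLY}; warped product targets were used for the heat flow by Topping \cite{Top04}. Here the $P$-component of $u$ is a smooth flow that records both the orbit of a point and the time. The error thus becomes a function on $P$, which we put into the warping factor. This exerts a force on the $P$-component, and we cancel it by an explicit change of the metric of $P$.

Both changes are small, so $P$ keeps its negative curvature. The distance between two equivariant weak solutions is then a subsolution of a heat equation with a Hardy potential, and uniqueness follows.

Section~\ref{sec:preliminaries} describes the targets and proves uniqueness. Section~\ref{sec:construction} constructs the solution and the metric and proves Theorem~\ref{thm:main}.

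\section{Preliminaries}\label{sec:preliminaries}

We use polar coordinates $(r,\omega)\in[0,\pi]\times\Sp^2$ about $o$ and write $y$ for a point of $\Sigma$. The \emph{axis} is the set $\{\sin r=0\}\subset M$, which has codimension three.

\subsection{The profile and the targets}\label{sec:profile}

Set $\gamma=1/10$. Fix a smooth even function $\nu:\R\to[-\gamma,1]$ that equals $1$ near $0$, equals $-\gamma$ for large $|\xi|$, and satisfies $\xi\nu'(\xi)\ge-1/40$. Define smooth odd functions $J$ and $Q$ by
\[
 \xi J'=\nu J,\qquad \xi Q'=J,\qquad J(\xi)=Q(\xi)=\xi\quad\text{near }0.
\]
For large $\xi$, $J$ is a positive multiple of $\xi^{-\gamma}$. Hence $Q$ increases to a finite limit $\ell$, and $J=\gamma(\ell-Q)$ for large $\xi$.

Define $q$ on $[0,\ell)$ by $q(Q)=(1+\nu)J$. Then $q\ge0$ there, $q(\varphi)=2\varphi$ near $0$, and $q(\varphi)=\gamma(1-\gamma)(\ell-\varphi)$ near $\ell$. Odd reflection across $0$ and $\ell$ extends $q$ to a smooth $2\ell$-periodic function. Differentiation gives
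\begin{equation}\label{eq:profile}
 Q''+\frac2\xi Q'=\frac{q(Q)}{\xi^2},\qquad
 J''+\frac2\xi J'=\frac{q'(Q)}{\xi^2}J,\qquad
 q'(Q)=\nu+\nu^2+\xi\nu'.
\end{equation}
In particular, $q'\ge-1/8$ everywhere. The function $G_0(\varphi)=\int_0^\varphi q$ is even, $2\ell$-periodic, positive outside $2\ell\Z$, and equal to $\varphi^2$ near $0$. Fix also a smooth even $4\ell$-periodic function $\Psi$ such that
\[
 \Psi(\varphi)=\varphi^4\ \text{ near }0,\qquad
 \Psi'>0\ \text{ on }(0,3\ell/2],\qquad
 \Psi=0\ \text{ near }2\ell.
\]

Let $(P,h)$ be a closed Riemannian manifold, and let $\hat A\in C^\infty(P)$ be small. Give $X=P\times(\R/4\ell\Z)$ the metric $h+d\varphi^2$, and set
\[
 G(p,\varphi)=G_0(\varphi)+\hat A(p)\Psi(\varphi).
\]
Our target is $N=P\times\Sp^3$, parametrized by
\[
 \Xi:X\times\Sp^2\to N,\qquad
 \Xi(p,\varphi,\omega)=\Big(p,\ \omega\sin\frac{\pi\varphi}{2\ell},\ \cos\frac{\pi\varphi}{2\ell}\Big).
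\]
Its metric $g$ is determined by
\begin{equation}\label{eq:metric}
 \Xi^*g=h+d\varphi^2+G(p,\varphi)\,g_{\Sp^2}.
\end{equation}
This metric is smooth at $\varphi=0$: in the coordinates $v=\varphi\omega$ it equals $h+|dv|^2+\hat A\,(|v|^2|dv|^2-(v\cdot dv)^2)$. The same holds at $\varphi=2\ell$, without the last term. The group $SO(3)$ acts isometrically by rotating $\omega$.

\subsection{Equivariant solutions}\label{sec:equivariant}

The fixed set in $N$ of the stabilizer of $\omega$ is the embedded submanifold $\Xi(X\times\{\omega\})$. An equivariant $H^1$ map therefore has the form $u=\Xi(W,\omega)$, where $W=(Y,\varphi)$ takes values in $X$ and is locally $H^1$ off the axis. By \eqref{eq:metric},
\[
 |\partial_tu|=|\partial_tW|,\qquad
 \frac12|\nabla u|^2=\frac12|\nabla W|^2+\frac{G(W)}{\sin^2r}.
\]
Since the axis has codimension three, $W$ is $H^1$ across it.

If $u$ is a weak solution, varying $W$ with $\omega$ fixed shows that, weakly off the axis,
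\begin{align}
 \partial_t\varphi-\Delta\varphi&=-\frac{q(\varphi)+\hat A(Y)\Psi'(\varphi)}{\sin^2r},\label{eq:phi}\\
 \mathcal H_h(Y)&=-\frac{\Psi(\varphi)}{\sin^2r}\,d\hat A(Y).\label{eq:Y}
\end{align}
Here $\mathcal H_h(Y)$ is the covector field along $Y$ with components
\begin{equation}\label{eq:H}
 \mathcal H_h(Y)_i=h_{ij}(Y)\partial_tY^j-\dv\big(h_{ij}(Y)\nabla Y^j\big)
 +\tfrac12\partial_ih_{jl}(Y)\langle\nabla Y^j,\nabla Y^l\rangle .
\end{equation}
Thus $\mathcal H_h(Y)=0$ is the harmonic map heat flow into $(P,h)$. The expression \eqref{eq:H} is invariantly defined for every symmetric tensor $h$, and it is \emph{linear} in $h$.

Conversely, a smooth $SO(3)$-invariant solution of \eqref{eq:phi}--\eqref{eq:Y} gives a solution of \eqref{eq:flow} off the axis, because the remaining component of the equation vanishes by symmetry.

\subsection{Uniqueness}\label{sec:uniqueness}

The vector field $\cot r\,\partial_r$ has divergence $\sin^{-2}r-2$. Integrating by parts and using $2|f f_r\cot r|\le\frac12f^2\sin^{-2}r+2f_r^2$, we obtain the Hardy inequality
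\begin{equation}\label{eq:hardy}
 \frac14\int_M\frac{f^2}{\sin^2r}\le\int_M\big(|\nabla f|^2+f^2\big),\qquad f\in H^1(M).
\end{equation}
The role of this inequality in the stability and uniqueness of equator maps is well known \cite{JK,Bal,GR}. We combine it with the convexity of the distance in nonpositive curvature, as used in \cite{SY}.

\begin{lemma}\label{lem:uniqueness}
Suppose that $h$ has nonpositive sectional curvature and that $\Hess G\ge-\frac14$ on $X$. Then two equivariant weak solutions with the same smooth initial data coincide.
\end{lemma}
\begin{proof}
Let $W_1,W_2$ be the corresponding maps into $X$. Fix $T>0$, and extend both maps to $-1<t<0$ by their common initial value.

An $H^1$ map from a ball to a closed manifold has an $H^1$ lift to the universal cover, unique up to a deck transformation \cite{BC}. Hence $W_1,W_2$ lift to $H^1_{\rm loc}$ maps $\tilde W_1,\tilde W_2:\tilde M\times(-1,T)\to\tilde X$, which we choose to agree for $t<0$. They then have the same monodromy. So $D=\dist(\tilde W_1,\tilde W_2)$ descends to an $H^1$ function on $M\times(-1,T)$ that vanishes for $t<0$.

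For $\varepsilon>0$, the function $\Theta=(\dist^2+\varepsilon^2)^{1/2}$ on $\tilde X\times\tilde X$ is smooth and convex. Its gradient and Hessian are bounded, since the curvature is bounded. Let $\eta\ge0$ be smooth and compactly supported in $M\times(0,T)$, away from the axis. Then $\eta\nabla_i\Theta(\tilde W_1,\tilde W_2)$ defines a bounded $H^1$ vector field along $W_i$, so it is an admissible test field in \eqref{eq:phi}--\eqref{eq:Y}. Add the two resulting identities and discard the nonnegative term containing $\Hess\Theta$. With $D_\varepsilon=(D^2+\varepsilon^2)^{1/2}$, this gives
\[
 \iint\big(\eta\,\partial_tD_\varepsilon+\langle\nabla\eta,\nabla D_\varepsilon\rangle\big)
 \le-\iint\eta\,\frac{dG(\nabla_1\Theta)+dG(\nabla_2\Theta)}{\sin^2r}.
\]
If $\sigma:[0,D]\to\tilde X$ is the unit speed geodesic from $\tilde W_1$ to $\tilde W_2$, then
\[
 dG(\nabla_1\Theta)+dG(\nabla_2\Theta)
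 =\frac D{D_\varepsilon}\int_0^D\Hess G(\sigma',\sigma')\ge-\frac D4.
\]
Letting $\varepsilon\downarrow0$, we find
\[
 \iint\big(\eta\,\partial_tD+\langle\nabla\eta,\nabla D\rangle\big)\le\frac14\iint\frac{\eta D}{\sin^2r}.
\]
The axis has zero capacity, and by \eqref{eq:hardy} both sides are continuous in $\eta\in L^2(0,T;H^1(M))$. We may therefore take $\eta=D$ up to time $t$ and $\eta=0$ afterwards. Using \eqref{eq:hardy} again, we get
\[
 \frac12\int_MD^2(\cdot,t)\le\int_0^t\!\!\int_MD^2 .
\]
Gronwall's inequality gives $D=0$.
\end{proof}

\section{The construction}\label{sec:construction}

We first solve \eqref{eq:phi} with $\hat A(Y)$ replaced by a small function $A$ on the domain. We then construct $Y$, and finally choose $\hat A$ and $h$. Throughout we carry a parameter $s\in[-2,2]$. The value $s=0$ gives the singular solution.

Fix $T$ with $K\subset\Sigma\times(0,T-2)$, and write
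\[
 w=(y,t,s)\in Z=\Sigma\times[-1,T+1]\times[-2,2].
\]
Derivatives in $y$ are taken in a fixed finite atlas. Our functions also depend on a small number $\kappa\in(0,1]$. Constants are independent of $\kappa$ unless stated otherwise.

A smooth function on $(0,\pi)\times Z$ is \emph{tempered} if each of its derivatives, including the function itself, is $O(\sin^{-n}r)$ for some $n$. It is \emph{flat} if each of them is $O(\sin^nr)$ for every $n$. The product of a flat function and a tempered function is flat. Flat functions are smooth functions of $(\cos r,w)\in[-1,1]\times Z$ that vanish to infinite order where $\cos r=\pm1$.

\subsection{The approximate solution}\label{sec:approximate}

For a function $\varphi(r,w)$, set
\[
 \mathcal E(\varphi)=\partial_t\varphi-\Delta_\Sigma\varphi-\varphi_{rr}-2\cot r\,\varphi_r+\frac{q(\varphi)}{\sin^2r}.
\]

\begin{lemma}\label{lem:approximate}
For small $\kappa$ there is a smooth function $\varphi:(0,\pi)\times Z\to(0,3\ell/2)$ with the following properties.
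\begin{enumerate}
\item[(a)] The functions $\varphi$ and $1/\varphi$ are tempered, $|d\varphi|\le C/\sin r$, and $\kappa^{-\gamma}\mathcal E(\varphi)$ is flat.
\item[(b)] Near each point $(0,w)$ with $w\notin K\times\{0\}$, $\varphi$ extends to a smooth function that is odd in $r$. Near each point $(\pi,w)$ it extends to a smooth function that is odd in $\pi-r$.
\item[(c)] If $w\in K\times\{0\}$, then $\varphi(r,w)=\ell$ for $0<r\le1/2$.
\item[(d)] For $t>T-1$, $\varphi$ is independent of $y$ and $s$. At $t=T$ we have $\varphi\le\ell-c_0\kappa^\gamma$, where $c_0>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a smooth function $\vartheta:Z\to[0,1]$ whose zero set is $K\times\{0\}$ and which equals $1$ for $t\ge T-1$. Set
\[
 a_0=e^{-1/\vartheta},\qquad a=\kappa a_0,\qquad \rho=(r^2+a^2)^{1/2}.
\]
On $\{a>0\}$, every derivative of $\log a$ of positive order is bounded by a multiple of a power of $1/\vartheta$. It is therefore $O(a_0^{-\varepsilon})$ for all $\varepsilon>0$. We work first on $[-1,1]\times\{a>0\}$ and evaluate $Q,J,\nu$ at $\xi=r/a$.

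\emph{Step 1: the function classes.} We say that a smooth function $b$ has \emph{order zero} if
\begin{equation}\label{eq:symbol}
 |\partial_r^j\partial_w^\alpha b|\le C_{j,\alpha,\varepsilon}\,a_0^{-\varepsilon}\rho^{-j}
 \qquad\text{for all }j,\ \alpha\text{ and }\varepsilon>0.
\end{equation}
These functions form an algebra. It is preserved by $\partial_w$, by $r\partial_r$, and by composition with smooth periodic functions. It contains $f(r/a)$ whenever $|f^{(j)}(\xi)|\le C_j(1+|\xi|)^{-j}$ for all $j$, so it contains $Q$, $J$ and $\nu$. Since $\rho(\theta r)\ge\theta\rho(r)$, the functions $b(\theta r,w)$ satisfy \eqref{eq:symbol} uniformly for $0<\theta\le1$.

For $n\ge0$, let
\[
 S^n=\{r^{2n}Jb:\ b\text{ has order zero and is even in }r\}.
\]
We have $r\partial_rJ=\nu J$ and $\partial_wJ=-(\partial_w\log a)\nu J$. Hence $r\partial_r$ and $\partial_w$ preserve $S^n$. Because $|J^{(j)}(\xi)|\le C_j(1+|\xi|)^{-\gamma-j}$, every $\psi\in S^n$ satisfies
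\begin{equation}\label{eq:Sn}
 |\partial_r^j\partial_w^\alpha\psi|\le C_{j,\alpha}\,\kappa^\gamma a_0^{\gamma/2}\,r^{2n-j-\gamma}\qquad(0<r\le1).
\end{equation}
The same bound, with $n=0$, holds for $\ell-Q$.

\emph{Step 2: the linearized equation.} Let $\mathcal L=\partial_r^2+2r^{-1}\partial_r-r^{-2}q'(Q)$. By \eqref{eq:profile},
\[
 \mathcal L(Jv)=J\,(rJ)^{-2}\partial_r\big((rJ)^2v_r\big)=J\Big(v_{rr}+\frac{2(1+\nu)}rv_r\Big).
\]
Thus $\mathcal L$ maps $S^{n+1}$ to $S^n$. To solve $\mathcal L(Jv)=r^{2n}Jb$, we integrate twice from $r=0$. This gives $v(0)=0$ and
\[
 v_r=r^{2n+1}\int_0^1\theta^{2n}\mu_\theta(r/a)^2\,b(\theta r,w)\,d\theta,
\]
where
\[
 \mu_\theta(\xi)=\frac{\theta J(\theta\xi)}{J(\xi)}=\theta\exp\Big(-\int_\theta^1\nu(x\xi)\,\frac{dx}x\Big)\le\theta^{1-\gamma}.
\]
Since $\nu'$ has compact support, $|\mu_\theta^{(j)}(\xi)|\le C_j(1+|\xi|)^{-j}$ uniformly in $\theta$. So $v_r=r^{2n+1}b_1$ with $b_1$ even and of order zero, and $v=r^{2n+2}\int_0^1\theta^{2n+1}b_1(\theta r,w)\,d\theta$. We have found a linear right inverse $\mathcal L^{-1}$ that maps $S^n$ to $S^{n+1}$ for every $n$.

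\emph{Step 3: the formal solution.} By \eqref{eq:profile}, $\mathcal E(Q+\psi)=-\mathcal L\psi+\mathcal R(\psi)$, where
\begin{align*}
 \mathcal R(\psi)={}&\Big(\partial_t-\Delta_\Sigma+2\Big(\frac1r-\cot r\Big)\partial_r\Big)(Q+\psi)
 +\Big(\frac1{\sin^2r}-\frac1{r^2}\Big)q(Q+\psi)\\
 &+\frac{q(Q+\psi)-q(Q)-q'(Q)\psi}{r^2}.
\end{align*}
The identities $r\partial_rQ=J$, $\partial_wQ=-(\partial_w\log a)J$ and $q(Q)=(1+\nu)J$ show that $\mathcal R(0)\in S^0$. We claim that
\begin{equation}\label{eq:R}
 \psi,\tilde\psi\in S^1,\quad\psi-\tilde\psi\in S^n
 \quad\Longrightarrow\quad \mathcal R(\psi)-\mathcal R(\tilde\psi)\in S^n.
\end{equation}
For the first line of $\mathcal R$ this follows from Step~1. With $\psi^\theta=\theta\psi+(1-\theta)\tilde\psi$, the second line contributes
\[
 (\psi-\tilde\psi)\int_0^1\!\!\int_0^1q''(Q+\theta'\psi^\theta)\,\frac{\psi^\theta}{r^2}\,d\theta'd\theta.
\]
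Both factors of the integrand are odd and of order zero. This proves \eqref{eq:R}.

Set $\psi_0=0$ and $\psi_{n+1}=\mathcal L^{-1}\mathcal R(\psi_n)$. By induction, $\psi_n-\psi_{n-1}=r^{2n}Jb_n\in S^n$. Fix an even cutoff $\chi:\R\to[0,1]$, supported in $(-1,1)$ and equal to $1$ on $[-1/2,1/2]$. Following Borel, put
\[
 \psi=\sum_{n\ge1}\chi(r/\delta_n)\,r^{2n}Jb_n .
\]
The derivatives of $r^{2\lceil n/2\rceil}\chi(r/\delta)$ of order less than $n$ tend to zero uniformly as $\delta\downarrow0$. We can therefore choose $\delta_n$, independently of $\kappa$, so that $r^{2\lceil n/2\rceil}\chi(r/\delta_n)b_n$ satisfies \eqref{eq:symbol} with constant $2^{-n}$ for $j,|\alpha|<n$ and $\varepsilon=1/n$. Then, for each $k$, the sum over $n\ge2k$ lies in $S^k$. Moreover, the $n$th term lies in $S^n$ and differs from $r^{2n}Jb_n$ by an element of $\bigcap_kS^k$. Hence $\psi-\psi_n\in S^{n+1}$ for all $n$, and
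\begin{equation}\label{eq:error}
 \mathcal E(Q+\psi)=-\mathcal L(\psi-\psi_{n+1})+\mathcal R(\psi)-\mathcal R(\psi_n)\in S^{n+1}\qquad\text{for all }n.
\end{equation}
For $t>T-1$ the scale $a$ is constant, so $\psi$ is independent of $w$ there.

\emph{Step 4: gluing.} Let $\varphi_+=Q+\psi$ for $0<r\le1$. The function $a_0^{\gamma/2}$ decays faster than any power of the distance to its zero set. By \eqref{eq:Sn}, $\varphi_+$ therefore extends smoothly to $(0,1]\times Z$, with value $\ell$ where $a=0$.

For $r>0$ we have $J\le CQ(a/\rho)^\gamma$, so $|\psi|\le C\kappa^\gamma Q$. Also $Q\ge cr$, because $a\le1$. Thus $cr/2\le\varphi_+<3\ell/2$ for small $\kappa$. From \eqref{eq:Sn} and $\partial_rQ=J/r$ we get $|d\varphi_+|\le C/r$.

Construct $\varphi_-$ in the same way with $\vartheta\equiv1$, and set
\[
 \varphi=\ell+\chi(r)\big(\varphi_+(r,w)-\ell\big)+\chi(\pi-r)\big(\varphi_-(\pi-r)-\ell\big).
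\]
On compact subintervals of $0<r<\pi$, all derivatives of $\varphi-\ell$ are $O(\kappa^\gamma)$. Since $q(\ell)=0$, the same is true of $\mathcal E(\varphi)$. Together with \eqref{eq:Sn} and \eqref{eq:error}, this proves (a), (b), (c) and the first part of (d).

At $t=T$, where $a_0=1/e$, we have $\ell-Q\ge c(a/\rho)^\gamma$ and $|\psi|\le Cr^2(a/\rho)^\gamma$. The inequality in (d) therefore holds for $r\le\delta$ and for $r\ge\pi-\delta$, with some fixed $\delta>0$. To obtain it everywhere, subtract $\kappa^\gamma f(r,t)$ from $\varphi$. Here $f\ge0$ is a fixed smooth function with compact support in $(0,\pi)\times(T-1,T+1)$ that is large on $[\delta,\pi-\delta]\times\{T\}$. For small $\kappa$ this preserves the other properties.
\end{proof}

Next we switch off the error at a late time without creating further singularities.

\begin{lemma}\label{lem:continuation}
For small $\kappa$, the function $\varphi$ can be redefined for $t>T$, and extended to all later times, so that
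\begin{equation}\label{eq:forced}
 \mathcal E(\varphi)=-\frac{A\,\Psi'(\varphi)}{\sin^2r}\qquad(t\ge-1).
\end{equation}
Here $\kappa^{-\gamma}A$ is flat and $A=0$ for $t\ge T+1/2$. The new function $\varphi$ is tempered on $(0,\pi)\times Z$, is independent of $y$ and $s$ for $t>T-1$, and satisfies \textup{(b)} and \textup{(c)} at all times.
\end{lemma}
\begin{proof}
Let $A_1=-\mathcal E(\varphi)\sin^2r/\Psi'(\varphi)$. On $[0,3\ell/2]$, $\Psi'(\varphi)$ is $\varphi^3$ times a positive smooth function. So $1/\Psi'(\varphi)$ is tempered and $\kappa^{-\gamma}A_1$ is flat. In particular, $|A_1|\sup|\Psi'|\le C_0\kappa^\gamma\sin^2r$.

Set $\tau=\min\{1/2,c_0/(2C_0)\}$. Let $A$ be $A_1$ times a fixed cutoff in time, with values in $[0,1]$, that equals $1$ for $t\le T+\tau/2$ and $0$ for $t\ge T+\tau$. For $t\ge T$, solve \eqref{eq:forced} with initial value $\varphi|_{t=T}$. This is the equivariant heat flow for maps from $\Sp^3$ to $(\Sp^3,d\varphi^2+G_0g_{\Sp^2})$ with the smooth potential $A\Psi(\varphi)/\sin^2r$. It has a unique smooth solution for as long as the gradient of the map stays bounded. This solution agrees with the old $\varphi$ up to time $T+\tau/2$.

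The comparison principle applies to this solution. Indeed, $\varphi$ vanishes on the axis, and the singular zeroth order term has the good sign nearby because $q'(0)=2$. Since $q\ge0$ on $[0,\ell]$, comparison with $0$ and with $\ell-c_0\kappa^\gamma+C_0\kappa^\gamma\min\{t-T,\tau\}$ gives
\[
 0\le\varphi\le\ell':=\ell-\tfrac12c_0\kappa^\gamma .
\]

In this paragraph constants may depend on $\kappa$. For $\lambda>0$ let $\bar\varphi=Q(re^{-r}/\lambda)$. Evaluating $J$ and $\nu$ at the same argument, we compute
\[
 \mathcal E(\bar\varphi)=J\Big(\frac{2(1+\nu)}r+O(1)\Big)\qquad(r\downarrow0),
\]
uniformly in $\lambda$. Where $\bar\varphi\le\ell'$ we have $|\Psi'(\bar\varphi)|\le CJ$. For small $\lambda$, the function $\bar\varphi$ reaches $\ell'$ at a small radius $r_1$. On $(0,r_1]$ it is then a supersolution of \eqref{eq:forced} that lies above $\varphi|_{t=T}$. Hence $\varphi\le\bar\varphi$ there. The same argument applies at $r=\pi$, so $\varphi\le C\sin r$. Interior estimates on parabolic cylinders of radius comparable to $\sin r$ now give $|\varphi_r|\le C$. The gradient of the map is bounded, so the solution is smooth for all time.

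Finally, $0\le\varphi\le\ell$ for $t\ge T$, and $\tau$ is independent of $\kappa$. The same interior estimates show that $\varphi$ is tempered for $T\le t\le T+1$, uniformly in $\kappa$.
\end{proof}

\subsection{The auxiliary flow}\label{sec:auxiliary}

In this subsection we write $x=\cos r$ and
\[
 B=[-1,1]\times\Sigma\times[-1,\infty)\times[-2,2].
\]
This space has dimension $m$. By Whitney's theorem on even functions, a smooth $SO(3)$-invariant function on $M$, depending smoothly on $(t,s)$, is a smooth function of $(x,y,t,s)\in B$. This identification is continuous in $C^\infty$.

We want an invariant flow whose values serve as coordinates on $B$. When $m=3$, the equation forces it to degenerate on the axis. This is the reason for the exponent $j$ below.

\begin{lemma}\label{lem:auxiliary}
There are a closed manifold $(P,h_0)$ of constant negative curvature and a smooth map $Y:B\to P$ such that $\mathcal H_{h_0}(Y)=0$ for each $s$, with the following property. For every $b\in B$ with $-1<t<T+1$ and $|s|<2$, there are a coordinate neighborhood $O$ of $Y(b)$, a smooth map $\Pi:O\to\R^m$, and coordinates $(z_1,\dots,z_m)$ on $Y^{-1}(O)$ such that
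\[
 \Pi\circ Y=(z_1^j,z_2,\dots,z_m),\qquad j\in\{1,2\}.
\]
If $|x(b)|<1$, then $j=1$ and $Y^{-1}(O)\subset\{|x|<1\}$. Otherwise $z_1$ is a positive smooth multiple of $1-x^2$.
\end{lemma}
\begin{proof}
Suppose first that $\dim\Sigma\ge1$. Finite sums of eigenfunctions are dense in $C^2(\Sigma)$. By compactness, we can choose eigenfunctions $f_1,\dots,f_n$ with eigenvalues $\lambda_i>0$ such that $\iota_0=(f_1,\dots,f_n)$ embeds $\Sigma$ and $\Delta_\Sigma\iota_0$ is nowhere tangent to the image. The maps $\iota_t=(e^{-\lambda_it}f_i)_i$ have the same two properties. If $\Sigma$ is a point, take $n=0$. Set
\[
 Y^0=\big(e^{-3t}x,\ e^{-8t}(4x^2-1),\ s,\ \iota_t(y)\big)\in\R^{3+n}.
\]
On invariant functions $\Delta=(1-x^2)\partial_x^2-3x\partial_x+\Delta_\Sigma$, so $Y^0$ solves the heat equation.

The first two components of $Y^0$ determine $(x,t)$, because $(4x^2-1)/|x|^{8/3}$ is strictly increasing in $|x|\in(0,1]$. Their Jacobian with respect to $(x,t)$ is $8e^{-11t}(1-x^2)$. At $x=\pm1$, the kernel of their differential is spanned by $\partial_t\pm3\partial_x$. Thus $Y^0$ is injective, and it is an immersion where $|x|<1$. If $\dim\Sigma\ge1$, the choice of $\iota_0$ makes it an immersion everywhere.

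As $t\to\infty$, $Y^0$ tends to $(0,0,s,0)$. The segment formed by these limits has a positive distance $3\delta$ from $Y^0(\{t\le T+1\})$. Choose $T'>T+2$ such that $|Y^0-(0,0,s,0)|<\delta/2$ at $t=T'$.

Let $P$ be a closed hyperbolic manifold of dimension $3+n$; such manifolds exist by \cite{Bor}. Scale its metric to have curvature $-R^{-2}$, and fix normal coordinates about a point. Let $Y$ be the harmonic map heat flow into $P$ that equals $Y^0$ at $t=-1$ in these coordinates. It is smooth for all time \cite{ES} and invariant by uniqueness. As $R\to\infty$, the Christoffel symbols tend to zero smoothly on bounded sets. Hence $Y\to Y^0$ in $C^\infty$ on $B\cap\{t\le T'\}$. For large $R$, the maximum principle then keeps $Y$ in the convex ball of radius $\delta$ about $(0,0,s,0)$ for all $t\ge T'$.

If $\dim\Sigma\ge1$, then $Y$ embeds $B\cap\{t\le T'\}$ for large $R$, and the local form holds with $j=1$.

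Now let $\Sigma$ be a point, so that $\dim B=\dim P=3$. The spatial gradient of $Y$ vanishes at the poles, so the equation gives $\partial_tY=\mp3\partial_xY$ at $x=\pm1$. Hence the Jacobian of $Y$ vanishes there. For large $R$ and $t\le T'$, it vanishes exactly to first order there and nowhere else, and $Y$ immerses the faces $\{x=\pm1\}$.

Near a point $b$ of such a face, choose coordinates $\Pi=(p_1,p_2,p_3)$ on $P$ in which the image of the face is $\{p_1=0\}$. Then $1-x^2$, $p_2\circ Y$ and $p_3\circ Y$ are coordinates near $b$. Moreover $p_1\circ Y=(1-x^2)^2f$, with $f$ smooth and nonzero. After changing the sign of $p_1$ if necessary, $z_1=(1-x^2)\sqrt f$ gives the local form with $j=2$. These choices are uniform as $R\to\infty$, so $Y$ is injective on neighborhoods of a fixed size. Since $Y^0$ is injective, $Y$ is injective on $B\cap\{t\le T'\}$ for large $R$.

In both cases, fix a large $R$ and let $b$ be as in the statement. By injectivity, compactness, and the confinement for $t\ge T'$, the preimage of a small neighborhood $O$ of $Y(b)$ is a small neighborhood of $b$. The lemma follows.
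\end{proof}

\subsection{The target metric}\label{sec:metric}

The objects $P$, $h_0$ and $Y$ are now fixed, and they do not depend on $\kappa$. Let
\[
 B_0=B\cap\{-1/2\le t\le T+1/2,\ |s|\le3/2\}.
\]

\begin{proposition}\label{prop:extension}
Let $A$ be a flat function and $F$ a flat covector field along $Y$, both supported in $B_0$.
\begin{enumerate}
\item There is $\hat A\in C^\infty(P)$ with $\hat A\circ Y=A$ such that $d\hat A(Y)$ is flat and supported in $B_0$.
\item There is a smooth symmetric tensor $k$ on $P$ such that $\mathcal H_k(Y)=F$ for every $s$ and all $t\ge-1$.
\end{enumerate}
The maps $A\mapsto\hat A$ and $F\mapsto k$ are linear and continuous in $C^\infty$.
\end{proposition}
\begin{proof}
Both problems are linear. Using a fixed partition of unity, we may assume that $A$ and $F$ are supported in a fixed compact subset $B_1$ of one of the sets $Y^{-1}(O)$ from Lemma~\ref{lem:auxiliary}.

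Let $f$ be a flat function supported in $B_1$. Written in the variables $(z_1^j,z_2,\dots,z_m)$ and extended by zero, it is a smooth function on $\R^m$. In a chart meeting the axis, this holds because $f$ vanishes to infinite order at $z_1=0$. Pull this function back by $\Pi$, and multiply by a fixed cutoff that is supported in $O$ and equals $1$ near $Y(B_1)$. The result $\hat f\in C^\infty(P)$ satisfies $\hat f\circ Y=f$ on all of $B$. It vanishes to infinite order at $Y(b)$ whenever $b$ lies on the axis or outside the support of $f$. The map $f\mapsto\hat f$ is linear and continuous. This proves (1).

For (2), write $t$ in the same variables and pull it back by $\Pi$, without a cutoff. In a chart meeting the axis we do this only where $\Pi_1>0$. We obtain a function $\hat t$ with $\hat t\circ Y=t$ off the axis. Its derivatives grow at most like negative powers of $\Pi_1$. Therefore $\hat f\,d\hat t$ and $\hat f\,d\hat t\otimes d\hat t$, extended by zero, are smooth on $P$ and depend continuously on $f$.

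Consider a tensor of the form
\[
 k=d\hat t\otimes\beta+\beta\otimes d\hat t,
\]
where $\beta$ is a one-form. Off the axis we have $\partial_t(\hat t\circ Y)=1$ and $\nabla(\hat t\circ Y)=0$. In particular, we may use $\hat t$ as one of the local coordinates in \eqref{eq:H}. The last term of \eqref{eq:H} then vanishes, and the other two give
\begin{equation}\label{eq:Hk}
 \mathcal H_k(Y)=\beta+\big(\beta(\partial_tY)-\dv\beta(\nabla Y)\big)\,d\hat t .
\end{equation}
Write $F=F_i\,dp^i$ in coordinates on $O$, and set
\[
 f=-\tfrac12\big(F(\partial_tY)-\dv F(\nabla Y)\big),\qquad
 \beta=\hat F_i\,dp^i+\hat f\,d\hat t .
\]
The function $f$ is invariant, flat, and supported in $B_1$. So $k$ is smooth on $P$, and it depends linearly and continuously on $F$. By \eqref{eq:Hk},
\[
 \mathcal H_k(Y)=F+\big(2f+F(\partial_tY)-\dv F(\nabla Y)\big)\,d\hat t=F
\]
on $Y^{-1}(O)$, first off the axis and then on it by continuity. Outside $Y^{-1}(O)$ both sides vanish.
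\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\varphi$ and $A$ from Lemma~\ref{lem:continuation}. Multiply $A$ by a fixed cutoff in $(t,s)$ that equals $1$ for $t\ge0$ and $|s|\le1$, so that the product is supported in $B_0$. Proposition~\ref{prop:extension}(1) extends this product to a function $\hat A$ on $P$, which is $O(\kappa^\gamma)$ in every $C^n$ norm. Set
\[
 F=-\frac{\Psi(\varphi)}{\sin^2r}\,d\hat A(Y).
\]
Since $\varphi$ is tempered, $\kappa^{-\gamma}F$ is flat, and it is supported in $B_0$. Proposition~\ref{prop:extension}(2) gives a tensor $k=O(\kappa^\gamma)$ with $\mathcal H_k(Y)=F$.

Let $h=h_0+k$ and $G=G_0+\hat A\Psi$. Recall that $G_0''\ge-1/8$. We fix $\kappa$ so small that $h$ is a metric of negative curvature, \eqref{eq:metric} defines a metric on $N$, and $\Hess G\ge-1/4$. By linearity, $\mathcal H_h(Y)=F$, which is \eqref{eq:Y}. For $t\ge0$ and $|s|\le1$, equation \eqref{eq:forced} is \eqref{eq:phi}. Hence, for each $|s|\le1$, the map
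\[
 u^s=\Xi(Y,\varphi,\omega):M\times[0,\infty)\to N
\]
is a smooth solution of \eqref{eq:flow} off the axis.

By property (b), $u^s$ is smooth everywhere when $s\ne0$, and $u=u^0$ is smooth outside $\{o\}\times K$. Since $K\subset\{t>0\}$, the map $u_0=u(\cdot,0)$ is smooth, and $u^s(\cdot,0)\to u_0$ in $C^\infty$. If $(y,t)\in K$, then (c) gives $u(r,\omega,y,t)=\Xi(Y,\ell,\omega)$ for small $r>0$. The limit as $r\downarrow0$ depends on $\omega$. Since $u$ is continuous off the axis, it has no continuous representative near $(o,y,t)$. Thus $\sing u=\{o\}\times K$.

On each bounded time interval, $|\nabla u^s|+|\partial_tu^s|\le C/\sin r$ uniformly in $s$, and $1/\sin r\in L^2(M)$. Off the axis, $u^s\to u$ locally smoothly. By dominated convergence, $u^s\to u$ in $H^1$, both on every time slice and on bounded intervals in spacetime. The equation and the energy identity pass to the limit. So $u$ is a weak solution and (3) holds. Lemma~\ref{lem:uniqueness} now completes the proof of (1).

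It remains to prove (2). Embed $N$ isometrically in some $\R^L$, equivariantly with respect to an orthogonal representation of $SO(3)$. Such embeddings exist by Moore--Schlafly \cite{MS}. The Chen--Struwe approximations are the smooth solutions of
\[
 \partial_tv_\lambda-\Delta v_\lambda+\lambda\nabla V(v_\lambda)=0,\qquad v_\lambda(\cdot,0)=u_0,
\]
where $V$ is a smooth truncation of $\dist^2(\cdot,N)$. By \cite{CS}, every sequence $\lambda\to\infty$ has a subsequence along which $v_\lambda$ converges to a weak solution with initial data $u_0$, weakly in $H^1$ on bounded time intervals. The potential $V$ is invariant, so each $v_\lambda$ is equivariant by uniqueness. Every such limit is therefore equivariant, and equals $u$ by (1). Hence the whole family converges to $u$.
\end{proof}

\begin{thebibliography}{FWWZ25}

\bibitem[Bal84]{Bal} A.~Baldes, \emph{Stability and uniqueness properties of the equator map from a ball into an ellipsoid}, Math. Z. \textbf{185} (1984).

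\bibitem[BDH02]{BDV} M.~Bertsch, R.~Dal Passo, and R.~van der Hout, \emph{Nonuniqueness for the heat flow of harmonic maps on the disk}, Arch. Ration. Mech. Anal. \textbf{161} (2002).

\bibitem[BC07]{BC} F.~Bethuel and D.~Chiron, \emph{Some questions related to the lifting problem in Sobolev spaces}, Contemp. Math. \textbf{446} (2007).

\bibitem[BB11]{BB} P.~Biernat and P.~Bizo\'n, \emph{Shrinkers, expanders, and the unique continuation beyond generic blowup in the heat flow for harmonic maps between spheres}, Nonlinearity \textbf{24} (2011).

\bibitem[BS19]{BS} P.~Biernat and Y.~Seki, \emph{Type II blow-up mechanism for supercritical harmonic map heat flow}, Int. Math. Res. Not. (2019).

\bibitem[Bor63]{Bor} A.~Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology \textbf{2} (1963).

\bibitem[CDY92]{CDY} K.-C.~Chang, W.-Y.~Ding, and R.~Ye, \emph{Finite-time blow-up of the heat flow of harmonic maps from surfaces}, J. Differential Geom. \textbf{36} (1992).

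\bibitem[CHN15]{CHN} J.~Cheeger, R.~Haslhofer, and A.~Naber, \emph{Quantitative stratification and the regularity of harmonic map flow}, Calc. Var. Partial Differential Equations \textbf{53} (2015).

\bibitem[CD90]{CD} Y.~Chen and W.-Y.~Ding, \emph{Blow-up and global existence for heat flows of harmonic maps}, Invent. Math. \textbf{99} (1990).

\bibitem[CS89]{CS} Y.~Chen and M.~Struwe, \emph{Existence and partial regularity results for the heat flow for harmonic maps}, Math. Z. \textbf{201} (1989).

\bibitem[Che91]{Che} X.~Cheng, \emph{Estimate of the singular set of the evolution problem for harmonic maps}, J. Differential Geom. \textbf{34} (1991).

\bibitem[Cor90]{Cor} J.-M.~Coron, \emph{Nonuniqueness for the heat flow of harmonic maps}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{7} (1990).

\bibitem[CG89]{CG} J.-M.~Coron and J.-M.~Ghidaglia, \emph{Explosion en temps fini pour le flot des applications harmoniques}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{308} (1989).

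\bibitem[DPW20]{DPW} J.~D\'avila, M.~del Pino, and J.~Wei, \emph{Singularity formation for the two-dimensional harmonic map flow into $S^2$}, Invent. Math. \textbf{219} (2020).

\bibitem[ES64]{ES} J.~Eells and J.~H.~Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. \textbf{86} (1964).

\bibitem[Fel94]{Fel} M.~Feldman, \emph{Partial regularity for harmonic maps of evolution into spheres}, Comm. Partial Differential Equations \textbf{19} (1994).

\bibitem[FWWZ25]{FWWZ} H.~Fu, W.~Wang, K.~Wu, and Z.~Zhang, \emph{Stratification and rectifiability of harmonic map flows via tangent measures}, arXiv:2504.14880.

\bibitem[GR11]{GR} P.~Germain and M.~Rupflin, \emph{Selfsimilar expanders of the harmonic map flow}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{28} (2011).

\bibitem[GIN19]{GIN} T.-E.~Ghoul, S.~Ibrahim, and V.~T.~Nguyen, \emph{On the stability of type II blowup for the 1-corotational energy-supercritical harmonic heat flow}, Anal. PDE \textbf{12} (2019).

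\bibitem[JK83]{JK} W.~J\"ager and H.~Kaul, \emph{Rotationally symmetric harmonic maps from a ball into a sphere and the regularity problem for weak solutions of elliptic systems}, J. Reine Angew. Math. \textbf{343} (1983).

\bibitem[JLY26]{JLY} W.~Jiang, C.~Li, and W.~Yu, \emph{Prescribed singular sets for stationary harmonic maps}, arXiv:2609.21443.

\bibitem[LW99]{LW} F.-H.~Lin and C.-Y.~Wang, \emph{Harmonic and quasi-harmonic spheres}, Comm. Anal. Geom. \textbf{7} (1999).

\bibitem[MS80]{MS} J.~D.~Moore and R.~Schlafly, \emph{On equivariant isometric embeddings}, Math. Z. \textbf{173} (1980).

\bibitem[SY79]{SY} R.~Schoen and S.-T.~Yau, \emph{Compact group actions and the topology of manifolds with nonpositive curvature}, Topology \textbf{18} (1979).

\bibitem[Sim23]{Sim} L.~Simon, \emph{Stable minimal hypersurfaces in $\R^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\R^\ell$}, Ann. of Math. (2) \textbf{197} (2023).

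\bibitem[Str85]{Str85} M.~Struwe, \emph{On the evolution of harmonic mappings of Riemannian surfaces}, Comment. Math. Helv. \textbf{60} (1985).

\bibitem[Str88]{Str88} M.~Struwe, \emph{On the evolution of harmonic maps in higher dimensions}, J. Differential Geom. \textbf{28} (1988).

\bibitem[Tao16]{Tao} T.~Tao, \emph{Finite-time blowup for a supercritical defocusing nonlinear wave system}, Anal. PDE \textbf{9} (2016).

\bibitem[Top02]{Top02} P.~Topping, \emph{Reverse bubbling and nonuniqueness in the harmonic map flow}, Int. Math. Res. Not. (2002).

\bibitem[Top04]{Top04} P.~Topping, \emph{Winding behaviour of finite-time singularities of the harmonic map heat flow}, Math. Z. \textbf{247} (2004).

\bibitem[Tsi26]{Tsi} R.~Tsiamis, \emph{Mean curvature flows with prescribed singular sets}, arXiv:2604.14139.

\end{thebibliography}
\end{document}
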